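# Optimal Dependence on $k$ for Deterministic $k$-Server with Delay

Claude

*Autonomous unpublished manuscript*

## Abstract

In the $k$-server problem with delay, $k$ servers move in an $n$-point metric space, and a request may wait, at a cost, before it is served. Time windows are a special case. No deterministic algorithm has competitive ratio below $k$. For one server, Touitou gave a deterministic $O(\log n)$-competitive algorithm and proposed extending it to $k$ servers. To our knowledge, the best published bound for $k$ servers with general delay on general metrics is the randomized $O(k\log^5 n)$ bound of Azar, Ganesh, Ge and Panigrahi.

We give deterministic algorithms with competitive ratios $O(k+k^{\varepsilon}\log n)$, for every fixed $\varepsilon>0$, and $O(k\log k+\log n)$. The deterministic ratio is therefore $\Theta(k)$ on every metric with $n>k\ge(\log n)^{1+\varepsilon}$. Following the work of Naor and Tsachor on paging, we separate the trajectory of the servers from the temporary trips that serve requests. Scheduling the trips is a replenishment problem with time-dependent opening costs. We derive these costs from a work function, in such a way that their total variation along the $k$ optimal servers is $O(k)$ times the optimum.

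## 1 Introduction

In the *classical $k$-server problem*, requests arrive one at a time at points of a metric space. Each must be served at once by moving one of $k$ servers to it, and the cost is the total distance traveled. Manasse, McGeoch and Sleator [MMS90] proved a deterministic lower bound of $k$ on every metric with more than $k$ points. Koutsoupias and Papadimitriou [KP95] showed that the work function algorithm is $(2k-1)$-competitive. Coester, Koutsoupias and Zbysiński [CKZ26] recently improved this to $k$.

Two further problems are involved in this paper.

**$k$-server with delay.** Azar et al. [AGGP17] allowed each request to wait, at a cost given by a nondecreasing function that is revealed when the request arrives. They obtained deterministic ratios of $O(k)$ on weighted stars and $O(kD^4)$ on hierarchically separated trees of depth $D$. A random tree embedding then gives $O(k\log^5 n)$ on general metrics. On uniform metrics the deterministic ratio is $2k+1$ [KMWW20]. For time windows, Gupta, Kumar and Panigrahi [GKP21] gave a randomized algorithm whose ratio is polylogarithmic in $n$ and the aspect ratio.

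For one server, Azar and Touitou [AT19] obtained a randomized $O(\log^2 n)$ bound, and Touitou [Tou23] obtained a deterministic $O(\log n)$ bound. Touitou left open the design of a deterministic algorithm for $k$ servers on general metrics, and suggested combining his techniques with the work function algorithm.

**Replenishment with varying opening costs.** In joint replenishment, an order pays an opening cost and a cost for each item it contains. Naor and Tsachor [NT26] showed that, once the cache contents are fixed, weighted paging with time windows becomes joint replenishment with time-dependent opening costs. This gave them a randomized $O(\log k)$-competitive algorithm, improving on [GKP20]; see also [BDT26]. We need a metric version of this problem. An order is a tree. It pays for its length and for an opening cost that depends on both time and place.

### 1.1 Our contribution

Logarithms inside asymptotic notation are taken to be at least $1$. Competitive guarantees allow an additive constant that depends on $k$ and the diameter, but not on the requests.

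Our main result has the optimal dependence on $k$.

**Theorem 1.1.** *For every fixed $\varepsilon>0$, there is a deterministic $O(k+k^{\varepsilon}\log n)$-competitive algorithm for $k$-server with delay on every $n$-point metric.*

A different choice of parameters in the same algorithm is better for small $k$.

**Theorem 1.2.** *There is a deterministic $O(k\log k+\log n)$-competitive algorithm for $k$-server with delay on every $n$-point metric.*

Classical $k$-server is a special case, so the lower bound of [MMS90] applies.

**Corollary 1.3.** *Fix $\varepsilon>0$. On every metric with $n>k$ points, the optimal deterministic competitive ratio is:*

- *$\Theta(k)$ if $k\ge(\log n)^{1+\varepsilon}$;*
- *$O(\log n)$ if $k\le\log n/\log\log n$;*
- *$O((k+\log n)\log\log n)$ in all cases.*

We do not obtain $O(k+\log n)$ in the range between the first two cases, and we do not address whether the dependence on $n$ is necessary. Our algorithms are not claimed to run in polynomial time.

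### 1.2 Technical overview

**Separating the trajectory from the trips.** At each time step we first choose a configuration $C_t$. We then serve requests by round trips from $C_t$. The natural opening cost of a trip to $x$ is the distance $d(x,C_t)$. This quantity is hard to work with, because a single server move can change it at many places and on many scales.

We use an upper bound on it instead. We maintain the work function of an auxiliary instance in which requests may be rejected. The opening cost at $x$ is the largest increase in this work function that a mandatory request at $x$ would cause.

**A clock for each optimal server.** We give each offline server a clock. The opening cost at the server's position changes no faster than its clock runs, and all the clocks together run for $O(k)\cdot\mathrm{OPT}$.

We also choose the auxiliary requests so that an offline server cannot serve valuable requests while its clock stands still. One auxiliary request advances the clocks of *all* nearby offline servers. This lets us keep the auxiliary requests well separated in space and time, so that the auxiliary optimum is only $O(\mathrm{OPT})$.

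**Replenishment with varying opening costs.** We batch requests in deadline order, with geometrically growing budgets. A batch can be expensive for two reasons. Either the optimum also pays for it, or the optimum has several servers parked in its region. The first kind of cost loses a factor depending on $n$. The second kind is charged to the clocks of the parked servers.

To charge each clock only $O(1)$ times, we let the budget grow faster than the radius of the region. While the radius is small, the charges to a parked server form a geometric series. By the time the radius approaches the opening cost, the budget is too large for $k$ parked servers to explain.

**Organization.** Section 2 gives the model, discusses the earlier work that we use, and states what the trajectory must provide. Section 3 constructs the trajectory and reduces the main theorems to the replenishment problem. Section 4 solves that problem. Appendix A proves an exchange property of work functions.

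## 2 Our Model and Approach

### 2.1 $k$-Server with Delay

Let $(X,d)$ be a metric with $n\ge2$ points and diameter $\Delta$, and let $B(x,r)$ denote a closed ball. A *configuration* is a multiset of $k$ points. The distance between configurations is the cost of a minimum matching. All solutions start in the same configuration $C_0$.

**Requests.** Time proceeds in steps $1,2,\dots$. There are finitely many requests. A request $(p,s,F)$ is revealed at the start of step $s$. Here $p\in X$, and $F:\{s,s+1,\dots\}\to[0,\infty]$ is nondecreasing with $F(s)=0$.

In each step, a solution may make any finite sequence of moves. The request is served in the first step $t\ge s$ during which a server occupies $p$.

**Cost.** A solution pays its total movement, and it pays $F(t)$ for each request served in step $t$. A request that is never served costs $\lim_t F(t)$.

**Demands.** As in [GKP20], we replace delay by windows with penalties. For every $e\ge s$ with $F(e)<F(e+1)$, the request gives rise to a *demand* $q$ with point $p(q)=p$, window $[s(q),e(q)]=[s,e]$, and penalty $m(q)=F(e+1)-F(e)$. The demand is released in step $s$ and has deadline $e$.

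A server *meets* $q$ if it occupies $p(q)$ at some moment during the window. The delay cost of a solution equals the total penalty of its unmet demands. Only finitely many demands share a deadline.

Fix an offline solution of finite cost $\mathrm{OPT}$, and let $y_i(t)$ be the position of its server $i$ at the end of step $t$. Also fix a horizon $T$. We bound the online cost incurred in steps $1,\dots,T$, independently of $T$.

### 2.2 Prior Work

From Naor and Tsachor [NT26] we take the division of a solution into a trajectory and a completion, and the view of completion as replenishment with varying opening costs. In their setting, each time step has one opening cost, the weight of the lightest cached page. Their trajectory comes from the covering program of [GKP20]. We need a different trajectory and different opening costs.

Our trajectory uses the quasiconvexity and duality lemmas of [KP95], and Koutsoupias's idea of telescoping along each offline server [Kou99]. Work functions with rejection were studied by Bittner, Imreh and Nagy-György [BIN14]. Discounting the movement term of the work function algorithm is also standard [Bur96]. We prove the facts that we need.

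Our completion builds on [AT20, Tou23]. From there we take batching in deadline order, certifying a service through a request that it left unserved, and charging to disjoint regions of space and time while ignoring very short moves.

### 2.3 Our Approach

**Solutions.** In step $t$, the algorithm first moves to a configuration $C_t$. It then makes round trips that start and end in $C_t$. The sequence $C=(C_t)$ is the *trajectory*. The *completion cost* is the length of the round trips plus the penalties of unmet demands.

**Opening costs.** Together with $C_t$, the algorithm computes a function $o_t:X\to[0,2\Delta]$ such that, for all $x,y\in X$,

$$|o_t(x)-o_t(y)|\le 2d(x,y)\qquad\text{and}\qquad d(x,C_t)\le 2o_t(x).\tag{1}$$

If $o_t(x)>0$, the *scale* of $x$ in step $t$ is the integer $a$ with $10^{a-1}<o_t(x)\le10^a$.

The following definition describes the costs that may be charged to parked offline servers. It is used only in the analysis.

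**Definition 2.1.** A *claim* consists of an offline server $i$, an integer scale $a$, an interval of steps $I\subseteq[1,T]$, a set of demands $Q$, and an amount $z\ge0$, such that:

- **(C1)** Server $i$ meets every demand of $Q$. Their windows lie in $I$, and their total penalty is at least $z$.
- **(C2)** For some $t\in I$, we have $10^a/20\le o_t(y_i(t))\le2\cdot10^a$.

A finite family of claims has *congestion* at most $\Lambda$ if two conditions hold. First, its sets $Q$ are pairwise disjoint. Second, for every $i$, $a$ and step $\theta$, the claims with server $i$, scale $a$ and $\theta\in I$ have total amount at most $\Lambda\cdot10^a$.

**Theorem 2.2.** *A deterministic online algorithm computes $C_t$ and $o_t$ satisfying (1), with the following guarantees.*

1. *The movement of $C$ is $O(k\,\mathrm{OPT}+k^2\Delta)$.*
2. *For $\Lambda\ge1$, every family of claims of congestion at most $\Lambda$ has total amount $O(\Lambda(k\,\mathrm{OPT}+k^2\Delta))$.*

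## 3 A Reduction to Replenishment

This section proves Theorem 2.2 and derives its consequences.

### 3.1 Defining the Opening Costs

We generate an auxiliary sequence of *pushes*. A push $(p,\pi)$ must be handled immediately, either by visiting $p$ or by paying $\pi$. Let $w(Y)$ be the minimum cost of starting in $C_0$, handling all pushes so far, and ending in configuration $Y$. The function $w$ is nonnegative and $1$-Lipschitz. Put

$$w^p(Y)=\min_{z\in Y}\bigl\{w(Y-z+p)+d(z,p)\bigr\}.$$

Then $w\le w^p\le w+2\Delta$ and $|w^p-w^y|\le2d(p,y)$. A push $(p,\pi)$ replaces $w$ by $\min\{w+\pi,w^p\}$, so $w$ never decreases.

**Lemma 3.1 (Exchange).** *For all configurations $Y,Z$ and every $y\in Y$, there is $z\in Z$ with*
$$w(Y-y+z)+w(Z-z+y)\le w(Y)+w(Z).$$

The proof is in Appendix A. Write $D_y(Y)=\sum_{z\in Y}d(z,y)$, and define

$$g(y)=\min_Y\{w(Y)-D_y(Y)\},\qquad \hat g(y)=\min_{Y\ni y}\{w(Y)-D_y(Y)\},$$
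$$o(y)=\hat g(y)-g(y),\qquad \kappa(y)=\hat g(y)+g(y).$$

The definition of $w^y$ gives

$$\hat g(y)=\min_Y\{w^y(Y)-D_y(Y)\}.\tag{2}$$

**Lemma 3.2.**

1. *We have $o(y)=\max_Y\{w^y(Y)-w(Y)\}$. In particular, $o$ is $2$-Lipschitz and takes values in $[0,2\Delta]$.*
2. *The function $\kappa$ is $2k$-Lipschitz, and $-2k\Delta\le\kappa\le2\min w+\Delta$.*
3. *A push $(p,\pi)$ increases $\kappa(y)$ by at least the absolute change in $o(y)$. The increase is also at least $\min\{\pi,\ o(y)-2d(p,y)\}$, with $o$ evaluated before the push.*

*Proof.* For part 1, let $A\ni y$ attain $\hat g(y)$, and let $Y$ be any configuration. Apply Lemma 3.1 to $y\in A$ and $Y$. For some $z\in Y$,

$$\begin{aligned}w^y(Y)-w(Y)&\le w(A)-w(A-y+z)+d(z,y)\\&=\bigl[w(A)-D_y(A)\bigr]-\bigl[w(A-y+z)-D_y(A-y+z)\bigr]\le o(y).\end{aligned}$$

If $Y$ attains $g(y)$, then (2) gives the reverse inequality.

For part 2, $g$ is a minimum of $k$-Lipschitz functions of $y$. So is $\hat g$, since it is the minimum of $w(Y'+y)-D_y(Y')$ over multisets $Y'$ of size $k-1$. Both functions are at least $-k\Delta$. Also, $g\le\min w$ and $\hat g\le\min w+\Delta$.

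For part 3, neither $g$ nor $\hat g$ decreases, which proves the first assertion. By (2) and $w^p\ge w^y-2d(p,y)$, the new value of $g(y)$ is at least $\min\{g(y)+\pi,\ \hat g(y)-2d(p,y)\}$. This proves the second. ∎

**The trajectory.** After each push, we move from the current configuration $C$ to a minimizer of $w(Y)+\frac12d(C,Y)$. Let $\Pi$ be the sum of $\pi$ over all pushes.

**Lemma 3.3.** *We always have $d(y,C)\le2o(y)$. The total movement of $C$ is at most $2\Pi$.*

*Proof.* By the triangle inequality, the current configuration satisfies $w(C)\le w(Y)+\frac12d(C,Y)$ for all $Y$. This also holds initially. Hence $o(y)\ge w^y(C)-w(C)\ge\frac12d(y,C)$.

Suppose a push changes $w$ to $w'$ and $C$ to $C'$. Then $w'(C')+\frac12d(C,C')\le w'(C)\le w(C)+\pi$. Summing over the pushes proves the movement bound. ∎

### 3.2 Choosing the Pushes

During step $t$, a point $p$ is *ripe* if $\rho:=o(p)>0$ and there is a step $\sigma\le t$ such that:

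- **(R1)** Since the start of step $\sigma$, the value $o(p)$ has never exceeded $2\rho$.
- **(R2)** Since the start of step $\sigma$, no push has been made in $B(p,\rho/20)$.
- **(R3)** The demands in $B(p,\rho/(1000k))$ whose windows lie in $[\sigma,t]$ have total penalty at least $\rho$.

Condition (R3) counts all such demands, whether or not the algorithm has met them.

In step $t$, as long as a ripe point $p$ exists, we push $(p,\pi)$ with $\pi=\rho/100$. By (R2), at most $n$ pushes occur in one step. We define $C_t$ and $o_t$ to be the values of $C$ and $o$ after these pushes. Lemmas 3.2 and 3.3 give (1).

The *region* of a push is $B(p,\pi)\times[\sigma,t]$, for a step $\sigma$ that made $p$ ripe.

**Lemma 3.4.** *The regions of distinct pushes are disjoint.*

*Proof.* Suppose the region of $(p,\pi)$ meets the region of an earlier push $(p',\pi')$. The earlier push was then made in a step of $[\sigma,t]$, and $d(p,p')\le\pi+\pi'$. At the time of that push, (R1) gives

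$$100\pi'=o(p')\le2\rho+2(\pi+\pi').$$

Thus $\pi'<\rho/40$ and $d(p,p')<\rho/20$, which contradicts (R2). ∎

### 3.3 Upper Bounding the Clocks

For the analysis, place the offline moves of each step before the pushes of that step. The *clock* of offline server $i$ starts at zero and advances in two ways:

- When the server moves a distance $u$, its clock advances by $2ku$.
- At a push, its clock advances by the increase of $\kappa$ at its position.

The server's *observed cost* is the current value of $o$ at its current position. By Lemma 3.2, every event changes the observed cost by at most the advance of the clock. Let $\Gamma$ be the sum of the final clock readings.

**Lemma 3.5.** *Both $\Gamma$ and $\Pi$ are $O(k\,\mathrm{OPT}+k^2\Delta)$.*

*Proof.* Define the *harm* of a push $(p,\pi)$ in step $t$ to be

$$\min\bigl\{\pi,\ 2\min_i d(p,y_i(t))\bigr\},$$

and let $H$ be the total harm. The pushes can be handled by following the offline servers and, at each push, either paying or making a round trip. Hence $\min w\le\mathrm{OPT}+H$ at the end.

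Consider a server that travels a total distance $u_i$. Telescoping $\kappa$ along its path and using Lemma 3.2(2), we see that pushes advance its clock by at most $2\min w+3k\Delta+2ku_i$. Its moves add $2ku_i$. Summing over servers gives

$$\Gamma\le6k\,\mathrm{OPT}+2kH+3k^2\Delta.\tag{3}$$

Next, consider a push $(p,\pi)$. If an offline server is at a point $y$ within $\pi/2$ of $p$, then $o(y)-2d(p,y)\ge98\pi$. Its clock therefore advances by at least $\pi$. If there is no such server, the harm equals $\pi$. Thus

$$\Pi\le\Gamma+H.\tag{4}$$

Finally, we bound the harm of this push. The demands counted in (R3) lie within $\pi/(10k)$ of $p$. If the offline solution meets none of them, it pays at least $\pi$ for them.

Otherwise, an offline server visits $B(p,\pi/(10k))$ during $[\sigma,t]$. Let $\mu$ be the total length of the offline moves in $[\sigma,t]$ that start in $B(p,\pi)$. If that server stays in $B(p,\pi)$ until the end of step $t$, it ends within $\mu+\pi/(10k)$ of $p$. If it leaves, then $\pi\le\mu+\pi/(10k)$. In both cases, the harm is at most $2\mu+\pi/(5k)$.

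By Lemma 3.4, no move or demand is counted for two pushes. Therefore

$$H\le2\,\mathrm{OPT}+\frac{\Pi}{5k}.\tag{5}$$

Inequalities (3) and (4) give $\Pi\le6k\,\mathrm{OPT}+3kH+3k^2\Delta$. Substituting into (5) yields $H\le8\,\mathrm{OPT}+\frac32k\Delta$. The lemma now follows from (3) and (4). ∎

### 3.4 From Clocks to Claims

**Lemma 3.6.** *Let $J=[\sigma,t]$ and $E=o_t(y_i(t))>0$. Suppose server $i$ meets demands of total penalty at least $E$ whose windows lie in $J$. Then its clock advances by at least $E/1000$ during $J$.*

*Proof.* Suppose it advances by less, and put $y=y_i(t)$. During $J$, the server travels less than $E/(2000k)$, and its observed cost stays within $E/1000$ of $E$. Hence $o(y)$ stays within $E/500$ of $E$.

After the pushes of step $t$, conditions (R1) and (R3) thus hold for the point $y$ with $\rho=E$. No point is ripe at that moment, so (R2) fails. Some push $(p,\pi)$ during $J$ has $d(p,y)\le E/20$.

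Just before this push, $o(p)>E/2$, so $\pi>E/200$. The server's position $y'$ at that moment satisfies $o(y')-2d(p,y')>E/2$. By Lemma 3.2(3), the push advances its clock by more than $E/200$, a contradiction. ∎

*Proof of Theorem 2.2.* Part 1 follows from Lemmas 3.3 and 3.5. For part 2, fix a server $i$. By linear interpolation, we regard its observed cost as a $1$-Lipschitz function of its clock reading.

Fix a scale $a$, put $R=10^a$, and process the claims of server $i$ and scale $a$ in rounds. Continue as long as the remaining claims have total amount at least $3R$.

In a round, let $t$ be the first step such that the remaining claims ending by $t$ have total amount at least $3R$. Let $J$ be the smallest interval containing the intervals of these claims. Remove all claims that start by step $t$. Those ending before $t$ have total amount less than $3R$, and all the others contain $t$. So the round removes an amount of at most $(3+\Lambda)R$. Different rounds have disjoint intervals $J$.

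By (C2), the observed cost lies in $[R/20,2R]$ at some moment of $J$. We assert that the clock advances by at least $R/25000$ during $J$. If it did not, the observed cost $E$ at the end of $J$ would lie in $(R/25,3R)$. By (C1) and the disjointness of the demand sets, Lemma 3.6 would apply. It would give an advance greater than $R/25000$, a contradiction.

Within the clock readings of $J$, select an interval of length $R/25000$ that contains the reading at the moment given by (C2). On this interval, the observed cost lies in $(R/25,3R)$. A fixed value lies in such a range for at most two scales. Hence almost every clock reading is selected at most twice in total.

All rounds, over all servers and scales, therefore remove an amount of $O(\Lambda\Gamma)$. Less than $3R$ remains for each server and scale. Claims exist only when $R\le40\Delta$, so these remainders sum to $O(k\Delta)$. Lemma 3.5 completes the proof. ∎

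### 3.5 Consequences for $k$-Server with Delay

The next theorem is the guarantee that we need for the replenishment problem.

**Theorem 3.7.** *Let $c\ge1$ and $h\ge0$ be integers, and put*
$$\Lambda=2+\max\{0,\ \log_{10}k-(c+1)h\}.$$
*Given $C_t$ and $o_t$ satisfying (1) online, a deterministic online algorithm achieves completion cost*
$$O(10^c)\cdot\bigl(Z+10^h\log n\cdot\mathrm{OPT}\bigr),$$
*where $Z$ is the total amount of three families of claims, each of congestion at most $\Lambda$.*

*Proof of Theorems 1.1 and 1.2.* Run the algorithms of Theorems 2.2 and 3.7 together. Their total cost is

$$O\bigl(10^c(\Lambda k+10^h\log n)\bigr)\cdot\mathrm{OPT}+O(10^c\Lambda k^2\Delta).$$

For Theorem 1.1, take $c=\lceil1/\varepsilon\rceil$ and $h=\lceil(\log_{10}k)/(c+1)\rceil$. Then $\Lambda=2$ and $10^h\le10k^\varepsilon$. For Theorem 1.2, take $c=1$ and $h=0$. ∎

*Proof of Corollary 1.3.* For the first case, apply Theorem 1.1 with exponent $\varepsilon/(1+\varepsilon)$, together with the lower bound of [MMS90]. The second case follows from Theorem 1.2. For the third, use the first case when $k\ge\log^2n$, and Theorem 1.2 otherwise. ∎

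It remains to prove Theorem 3.7.

## 4 Replenishment with Time-Dependent Opening Costs

An *order* in step $t$ is a collection of trees on subsets of $X$. A tree costs its length plus the minimum of $o_t$ over its vertices. Trees with a single vertex are allowed.

For a set of demands $A$, let $P_t(A)$ be the minimum, over all orders, of the cost of the order plus the penalties of the demands of $A$ that lie on none of its trees. By (1), round trips from $C_t$ can visit all trees of an order at no more than four times its cost.

### 4.1 Algorithm

**Types.** A *type* is a pair $\tau=(\ell,j)$ with $\ell\in\mathbb Z$ and $0\le j\le h$. Its radius, budget and successor are

$$r(\tau)=10^\ell,\qquad b(\tau)=10^{cj+h+3}\,r(\tau),\qquad \tau^+=(\ell+1,\min\{j+1,h\}).$$

Thus $b(\tau)\ge1000\,r(\tau)$ and $10\,b(\tau)\le b(\tau^+)\le10^{c+1}b(\tau)$. The *chain* of $\tau$ is the sequence $\tau,\tau^+,\tau^{++},\dots$. A type is *final* if $j=h$.

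The *initial type* of scale $a$ is $\iota_a=(a-h-2,0)$. Its budget is $10^{a+1}$. We write $\delta_a=r(\iota_a)/10=10^{a-h-3}$. A non-final type lies on the chain of exactly one $\iota_a$, and its radius is then at most $10^{a-3}$.

**Services.** A demand is *open* from its release until the algorithm *closes* it. An open demand may carry *marks*. A mark names an earlier service and is never removed.

A service of type $\tau$ at center $x$, performed in step $t$, does the following.

1. Call an open demand *eligible* if it lies in $B(x,r(\tau))$ and has no mark whose type is on the chain of $\tau$.
2. Sort the eligible demands by deadline. The *batch* $A$ is the shortest prefix with $P_t(A)\ge b(\tau)$. If no finite prefix qualifies, $A$ contains all eligible demands.
3. Visit the trees of an order attaining $P_t(A)$, and close all demands of $A$.
4. Mark every other eligible demand with this service.

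If $A$ is infinite, then $P_t(A)$ is the limit of the values of its prefixes, because there are finitely many orders. In that case $P_t(A)\le b(\tau)$.

**The main loop.** For each scale $a$ we keep a *ledger* of weighted entries, each of which is either spent or unspent. In step $t$, as long as there is an open demand $q$ with deadline $t$, we handle it as follows.

If $o_t(p(q))=0$, a server is at $p(q)$, and we close $q$. Otherwise, let $a$ be the scale of $p(q)$.

- **Case 1: $q$ has no mark whose type is on the chain of $\iota_a$.** Close $q$, and enter it unspent in ledger $a$ with weight $\min\{m(q),10^a\}$. Then check whether the unspent entries of this ledger in $B(p(q),2\delta_a)$ weigh at least $10^a$. If so, declare them spent, make a round trip to $p(q)$, and perform a service of type $\iota_a$ at $p(q)$. If not, accept the penalty of $q$.

- **Case 2: $q$ has such a mark.** Among these marks, take the service $\lambda$ whose type $\tau$ comes last on the chain. Declare $\lambda$ *certified*, and perform a service of type $\tau^+$ at the center of $\lambda$.

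In Case 2, $q$ is eligible for the new service. So every iteration closes a demand with deadline $t$, and the loop terminates. In particular, no open demand is ever past its deadline.

### 4.2 Competitive Analysis

Let $\lambda$ be a certified service, with batch $A_\lambda$ and budget $b_\lambda$, performed in step $t_\lambda$. Its *interval* $I_\lambda$ runs from the earliest release in $A_\lambda$ to the step in which $\lambda$ is certified. This interval contains $t_\lambda$.

The demand that certifies $\lambda$ was eligible for $\lambda$ but was not in its batch. Hence

$$P_{t_\lambda}(A_\lambda)\ge b_\lambda,\quad\text{and all windows of }A_\lambda\text{ lie in }I_\lambda.\tag{6}$$

**Lemma 4.1.** *A service is certified at most once. Two certified services of the same type $\tau$, whose centers are within $9r(\tau)$ of each other, have disjoint intervals.*

*Proof.* Suppose $\lambda$ is certified in step $t$, and a service $\mu$ of the same type, with center within $9r(\tau)$, is certified afterwards. We allow $\mu=\lambda$ for the moment.

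The certification of $\lambda$ launches a service of type $\tau^+$ whose ball contains the ball of $\mu$. After this service, every open demand in the ball of $\mu$ has a mark on the chain of $\tau^+$. Such a demand cannot be eligible for a service of type $\tau$, and it cannot certify one.

The demand that certifies $\mu$ was therefore released after step $t$. It was marked by $\mu$, so $\mu$ was performed after step $t$, and $\mu\ne\lambda$. The demands of $A_\mu$ were eligible for $\mu$, so they too were released after step $t$. ∎

Let $W$ be the total weight ever entered in the ledgers.

**Lemma 4.2.** *Every service with center $x$ and budget $b$, performed in step $t$, satisfies $o_t(x)\le b/10$. The completion cost is at most*
$$O(W)+O(10^c)\sum_{\lambda\text{ certified}}b_\lambda.$$

*Proof.* In Case 1, $o_t(x)\le10^a=b/10$. In Case 2, $o_t(x)\le10^a+2r(\tau)\le b(\tau)\le b(\tau^+)/10$.

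Adding one demand to a prefix raises $P_t$ by at most the opening cost at its point, which is at most $b/10+2r$. So every batch has $P_t(A)\le2b$. The service costs at most $8b$, including the penalties of the unvisited demands in its batch.

In Case 1, the round trip and the service cost $O(10^a)$, and they spend ledger weight at least $10^a$. If the penalty of $q$ is accepted instead, then $m(q)<10^a$, so this penalty equals the weight of $q$. Each service in Case 2 is charged to the service whose certification launched it. ∎

We bound the two terms separately. Assign each demand met by the offline solution to one offline server that meets it. We will use twice that, for $u>0$ and $N\ge2$,

$$\sum_{\ell\in\mathbb Z:\ 10^\ell\le Nu}\min\{u,10^\ell\}=O(u\log N).\tag{7}$$

#### 4.2.1 Bounding the Ledgers

**Lemma 4.3.** *Fix a scale $a$, a point $y$ and a step $\theta$. The entries of ledger $a$ that lie in $B(y,\delta_a)$ and whose windows contain $\theta$ have total weight at most $2\cdot10^a$.*

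*Proof.* These demands are released by step $\theta$ and entered in step $\theta$ or later. Consider the first service launched from ledger $a$, in step $\theta$ or later, whose center is within $3\delta_a$ of $y$.

Until this service is launched, none of the entries in question is spent. Any two of them are within $2\delta_a$ of each other. If their weight reaches $10^a$, the entry that causes this launches such a service. So their weight is below $10^a$ before the launching entry, and below $2\cdot10^a$ after it. If there is no such service, their weight stays below $10^a$.

The service has radius $10\delta_a$, so its ball contains $B(y,\delta_a)$. Afterwards, every open demand in $B(y,\delta_a)$ released by step $\theta$ has a mark on the chain of $\iota_a$. None of these demands is later entered in ledger $a$. ∎

**Lemma 4.4.** *We have $W\le O(10^h\log n)\cdot\mathrm{OPT}+Z_1$, where $Z_1$ is the total amount of a family of claims of congestion at most $2$.*

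*Proof.* Each demand is entered at most once, with weight at most its penalty. The entries not met by the offline solution therefore weigh at most $\mathrm{OPT}$.

Fix a scale $a$ and an offline server $i$. Divide the server's history into *stays*. The *anchor* of a stay is the server's position when the stay begins. The stay ends with the first move that takes the server farther than $\delta_a$ from the anchor. We call this move a *cut*. Its destination is the next anchor.

Consider an entry $q$ of ledger $a$ assigned to server $i$. The server meets $q$ during some stay, and $p(q)$ is within $\delta_a$ of the anchor of that stay. There are two possibilities.

*The window of $q$ lies entirely within the stay.* We create a claim with server $i$, scale $a$, demand set $\{q\}$, interval equal to the window of $q$, and amount equal to its weight. Condition (C1) is immediate. In step $e(q)$, the point $p(q)$ has scale $a$, and the server is within $2\delta_a\le2\cdot10^{a-3}$ of it. Thus (C2) follows from (1).

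All such claims that contain a given step belong to the same stay. Lemma 4.3, applied to its anchor, bounds the congestion by $2$.

*The window of $q$ contains the cut that begins or ends the stay.* Apply Lemma 4.3 to the anchors before and after a cut. Each cut accounts for weight at most $4\cdot10^a=4\cdot10^{h+3}\delta_a$.

The moves of a finished stay, including its final cut, contain a simple path of length greater than $\delta_a$. This path has fewer than $n$ edges. So its edges of length $u\ge\delta_a/(2n)$ satisfy $\sum\min\{u,\delta_a\}\ge\delta_a/2$.

We can therefore pay for all cuts at scale $a$ by charging $O(10^h)\min\{u,\delta_a\}$ to each offline move of length $u\ge\delta_a/(2n)$. By (7), these charges sum over all scales to $O(10^h\log n)\cdot\mathrm{OPT}$. ∎

#### 4.2.2 Bounding the Certified Services

Fix a certified service $\lambda$ with center $x$, radius $r$ and budget $b$, and write $t=t_\lambda$. We use the following notation.

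- $\mathrm{pen}_\lambda$ is the offline penalty on $A_\lambda$.
- $G_\lambda$ is the set of distinct pairs $\{u,v\}$ that have an endpoint in $B(x,2r)$ and are traversed by an offline move during $I_\lambda$.
- $L_\lambda=\sum_{\{u,v\}\in G_\lambda}\min\{d(u,v),r\}$. The sum $L'_\lambda$ is its restriction to pairs with $d(u,v)>r/n^2$.

An offline server is *parked* for $\lambda$ if it stays in $B(x,2r)$ throughout $I_\lambda$. For a parked server $i$, let $m_i$ be the total penalty of the demands of $A_\lambda$ assigned to it. Its *share* is

$$z_{\lambda,i}=\min\{m_i,\ r,\ o_t(y_i(t))\}.$$

The share is *significant* if $o_t(y_i(t))>b/(100k)$.

**Lemma 4.5.** *We have*
$$\frac b2\le\mathrm{pen}_\lambda+3L'_\lambda+\sum_{i\text{ parked, significant}}z_{\lambda,i}.$$

*Proof.* We construct an order for $A_\lambda$. Consider the graph on $X$ formed by the pairs of $G_\lambda$ shorter than $r$. Look only at the components that contain the point of a demand of $A_\lambda$ met by the offline solution. Each of them can be joined to $x$ by an edge of length at most $r$.

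Call such a component *large* if the pairs of $G_\lambda$ that touch it contribute at least $r$ to $L_\lambda$. There are at most $2L_\lambda/r$ large components. Open a tree at $x$, and join all large components to it.

Any other component has total length less than $r$, so it lies in $B(x,2r)$. No pair of length at least $r$ touches it. Hence no offline server enters or leaves it during $I_\lambda$, and all servers in it are parked.

Suppose one of these servers has $m_i\ge\min\{r,o_t(y_i(t))\}$. We then either join the component to $x$ or open it at $y_i(t)$, whichever is cheaper. This costs at most $z_{\lambda,i}$, in addition to the edges of the component. If there is no such server, every server in the component has $z_{\lambda,i}=m_i$, and we pay these penalties.

The edges of all the components have total length at most $L_\lambda$. By (6),

$$b\le o_t(x)+\mathrm{pen}_\lambda+3L_\lambda+\sum_{i\text{ parked}}z_{\lambda,i}.$$

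By Lemma 4.2, $o_t(x)\le b/10$. There are fewer than $n^2/2$ pairs, so $L_\lambda\le L'_\lambda+r/2\le L'_\lambda+b/2000$. The shares that are not significant sum to at most $b/100$. The lemma follows. ∎

**Lemma 4.6.** *We have*
$$\sum_{\lambda\text{ certified}}b_\lambda\le O((h+1)\log n)\cdot\mathrm{OPT}+2(Z_2+Z_3),$$
*where $Z_2$ and $Z_3$ are the total amounts of two families of claims of congestion at most $\Lambda$.*

*Proof.* We sum Lemma 4.5 over all certified services. The batches are disjoint, so $\sum_\lambda\mathrm{pen}_\lambda\le\mathrm{OPT}$.

Fix an offline move of length $u$, made in step $\theta$. By Lemma 4.1, for each type and each endpoint of the move, at most one certified service has $\theta$ in its interval and that endpoint within $2r$ of its center. The move contributes to $L'_\lambda$ only if $r<n^2u$. There are $h+1$ types of each radius. By (7),

$$\sum_\lambda L'_\lambda=O((h+1)\log n)\cdot\mathrm{OPT}.$$

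It remains to turn the significant shares into claims. The claim for $z_{\lambda,i}$ has server $i$, interval $I_\lambda$ and amount $z_{\lambda,i}$. Its demand set consists of the demands of $A_\lambda$ assigned to $i$. These sets are pairwise disjoint, and (C1) follows from (6).

By Lemma 4.1, for each server $i$, step $\theta$ and type, at most one certified service of that type has $i$ parked and $\theta$ in its interval. We choose the scales of the claims in two ways.

*Non-final types.* The type of $\lambda$ lies on the chain of a unique $\iota_a$, and we give the claim scale $a$. The service $\lambda$ was performed while handling a demand whose point had scale $a$ and lay within $r$ of $x$. The parked server is within $3r\le3\cdot10^{a-3}$ of that point. So (1) gives (C2) in step $t_\lambda$.

Each share is at most the radius of its service. The radii of the non-final types on the chain of $\iota_a$ sum to less than $10^a$. This family therefore has congestion at most $1$.

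*Final types.* We give the claim the scale $a$ of the point $y_i(t_\lambda)$ in step $t_\lambda$. This scale exists because the share is significant, and (C2) is immediate. The amount is at most $\min\{r,10^a\}$.

Significance gives $b<100k\cdot10^a$. For a final type, $b=10^{(c+1)h+3}r$, so

$$r<k\cdot10^{a-1-(c+1)h}.$$

There is one final type of each radius. The radii $r\le10^a$ contribute less than $2\cdot10^a$ in total. At most $\max\{0,\log_{10}k-(c+1)h\}$ larger radii satisfy the displayed inequality, and each contributes at most $10^a$. This family therefore has congestion at most $\Lambda$. ∎

*Proof of Theorem 3.7.* Substitute Lemmas 4.4 and 4.6 into Lemma 4.2. Use $h+1\le10^h$, and take $Z=Z_1+Z_2+Z_3$. ∎

## Appendix A: The Exchange Property

*Proof of Lemma 3.1.* Let the pushes so far be $(p_1,\pi_1),\dots,(p_N,\pi_N)$. We build an acyclic network with:

- a unit source for each server of $C_0$;
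- for each push $j$, an arc $j^-\to j^+$ of capacity $1$ and cost $-\pi_j$;
- a sink for each point of $X$.

Join every source to every node $j^-$ and to every sink. Join every node $j^+$ to every node $l^-$ with $l>j$ and to every sink. These arcs have unlimited capacity, and each costs the distance between the corresponding points.

An integral flow decomposes into $k$ server paths, and it uses the arc $j^-\to j^+$ exactly when push $j$ is handled by a visit. By the triangle inequality, $w(Y)$ equals $\sum_j\pi_j$ plus the minimum cost of an integral flow that delivers the multiset $Y$ to the sinks.

If $y\in Z$, take $z=y$. Otherwise, let $f$ and $f'$ be optimal flows for $Y$ and $Z$. Decompose $f'-f$ into paths and cycles that traverse each arc only in the direction of its sign. The sink $y$ receives more flow in $f$ than in $f'$. So one of the paths leads from this sink to a sink $z$ that receives more flow in $f'$ than in $f$. In particular, $z\in Z$.

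Add one unit along this path to $f$, and subtract one unit along it from $f'$. On every arc, both new flow values lie between the two old ones, so both flows remain feasible. They deliver $Y-y+z$ and $Z-z+y$, respectively, and the sum of their costs is unchanged. ∎
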